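# Boundedness and Hölder continuity of the time derivative of p-caloric functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study interior regularity in time for $u_t=\operatorname{div}(|\nabla u|^{p-2}\nabla u)$. For every $1<p<2$ and in every dimension, we prove that locally bounded solutions have a locally bounded time derivative. For $p>2$, we prove that $u_t$ is Hölder continuous across the critical set whenever the elliptic $C^{p'}$-conjecture holds. This covers all $p>2$ in the plane, and $p$ close to $2$ or large in every dimension.

## 1. Introduction

A *$p$-caloric function* is a continuous weak solution, in an open subset of $\mathbb R^n\times\mathbb R$, of
$$u_t=\Delta_pu:=\operatorname{div}(|\nabla u|^{p-2}\nabla u),\qquad 1<p<\infty .$$
Every locally bounded weak solution has such a representative, and its spatial gradient is locally Hölder continuous [DF, D]. It is smooth where $\nabla u\neq0$. The classical theory does not say whether $u_t$ is bounded or continuous near the critical set $\{\nabla u=0\}$.

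**Previous results.**

- For $1<p<2$, the known interior estimates for $u_t$ are integral estimates. Lindqvist [L] proved $u_t\in L^\theta_{\rm loc}$ for some $\theta>1$. One has $u_t\in L^2_{\rm loc}$ for all $p$; see Dong, Peng, Zhang and Zhou [DPZZ]. Frehse and Schwarzacher [FS] estimated fractional derivatives of $u_t$.
- Pointwise bounds for global problems follow from the scaling argument of Bénilan and Crandall [BC]; see also Hao, Li and Zhao [HLZ]. These require time-independent boundary data and are not interior estimates.
- Lee, Lian, Yun and Zhang [LLYZ] asked whether $u_t$ is locally bounded, and proved that it is when $p>2$. Lee and Yun [LY] proved the same for the normalized equation, which is the borderline case of their Bernstein method.

To my knowledge, interior boundedness of $u_t$ was open for every $p<2$, and continuity of $u_t$ was open for every $p\ne2$, already in the plane.

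**New results.** Throughout, $Q_r=B_r\times(-r,0]$, and Hölder norms refer to the Euclidean distance in $(x,t)$.

**Theorem A.** *Let $n\ge1$ and $1<p<2$. If $u$ is $p$-caloric near $\overline Q_1$ and $|\nabla u|\le1$ in $Q_1$, then*
$$\|u_t\|_{L^\infty(Q_{1/2})}\le C(n,p).$$

The gradient is always locally bounded, so the normalization can be achieved by scaling. Together with [LLYZ], this shows that $p$-caloric functions are locally Lipschitz in $(x,t)$ for all $1<p<\infty$. Our proof covers all $p>1$ at once.

For $p>2$, consider the following property of the pair $(n,p)$.

> **(G)** There are $\alpha\in(\frac1{p-1},1)$ and $C$ such that $[\nabla U]_{C^\alpha(B_{1/2})}\le C\|U\|_{L^\infty(B_1)}$ for every bounded $p$-harmonic function $U$ in $B_1\subset\mathbb R^n$.

Property (G) is trivial for $n=1$. For $n\geq 2$ it is equivalent to the elliptic $C^{p'}$-conjecture [MWZ2, Theorem 2.2]. It is known in these cases:

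1. $n=2$ and all $p>2$, by Araújo, Teixeira and Urbano [ATU, Proposition 2];
2. any $n$ and $2<p<2+\varepsilon_n$, by a preprint of Lee and Lee [LL];
3. any $n$ and all sufficiently large $p$, by preprints of Ma, Wang and Zhu [MWZ1, MWZ2].

**Theorem B.** *Let $p>2$, and suppose that $n\le2$ or, more generally, that (G) holds. There are $\beta\in(0,1)$ and $C$, depending only on $n$ and $p$, with the following property. If $u$ is $p$-caloric near $\overline Q_1$ and $|\nabla u|\le1$ in $Q_1$, then $u_t$ exists everywhere in $Q_{1/2}$ and*
$$\|u_t\|_{C^\beta(Q_{1/2})}\le C .$$
*In particular, $p$-caloric functions are $C^1$ jointly in space and time, with locally Hölder continuous derivatives.*

The travelling wave $u=\big(\tfrac{p-2}{p-1}(x_1+t)_+\big)^{(p-1)/(p-2)}$ shows that $\beta\le 1/(p-2)$. We do not prove continuity of $u_t$ for $p<2$, or for pairs $(n,p)$ where (G) is unknown.

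**Method.** The starting point is the device behind the nonlinear Li–Yau inequality of Banerjee, Garofalo and Mahmoudian [BGM]. For a regularized flow, the quantity $H(\nabla u)-cu_t$ satisfies an exact Bochner identity, and $H$ can be chosen separately from the regularization. This gives coercivity that is uniform in the regularization parameter, with no assumption on the critical set.

We use the identity twice, with different functions $H$. The first choice shows that $u_t$ cannot jump across the critical set. The second gives a Li–Yau functional that carries an improved bound for $u_t$ from the noncritical set to the critical set. The first use is related to the inverse-weight estimates of Damascelli and Sciunzi [DS], and the second to the Bernstein arguments in [LLYZ, LY].

This coercivity is lost where $u_t$ is small, and for $p<2$ it does not absorb the cutoff errors. We handle both situations with a second tool, an energy estimate for the past minimum and the future maximum of $u-Mt$ (Section 3). That estimate alone gives Theorem A.

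Unless stated otherwise, constants $c,C>0$ depend only on $n$ and $p$.

## 2. The regularized equation

For $\varepsilon>0$ put $\langle q\rangle=(|q|^2+\varepsilon^2)^{1/2}$ and $A(q)=\langle q\rangle^{p-2}q$. We consider smooth solutions of
$$u_t=\operatorname{div}A(\nabla u).\tag{2.1}$$
Write
$$\varrho=\langle\nabla u\rangle,\qquad \omega=\varrho^{p-2},\qquad a=DA(\nabla u),\qquad \mathcal Lf=f_t-\operatorname{div}(a\nabla f).$$
The matrix $a$ is symmetric, with eigenvalues between $\min(1,p-1)\,\omega$ and $\max(1,p-1)\,\omega$. In particular,
$$|u_t|\le C\omega|D^2u|.\tag{2.2}$$
Differentiating (2.1) gives $\mathcal Lu_t=\mathcal Lu_{k}=0$, where $u_k=\partial_{x_k}u$. Hence, for every smooth $H$ and every constant $c_0$,
$$\mathcal L\big(H(\nabla u)-c_0u_t\big)=-a^{ij}H_{kl}(\nabla u)\,u_{ki}u_{lj}.\tag{2.3}$$

For $r,\mu>0$, the rescaled function
$$\tilde u(x,t)=\frac{u(x_0+rx,\;t_0+\mu^{2-p}r^2t)}{\mu r}\tag{2.4}$$
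solves (2.1) with parameter $\varepsilon/\mu$. At corresponding points, $\tilde\varrho=\varrho/\mu$ and $\tilde u_t=r\mu^{1-p}u_t$.

Let $\mathcal S$ be the class of functions $u\in C^\infty(\overline Q_4)$ that solve (2.1) for some $\varepsilon>0$ and satisfy $\varrho\le1$. It is invariant under $u\mapsto-u$. If $u\in\mathcal S$ and $\varrho\le\kappa$, then
$$\operatorname{osc}_{Q_4}u\le C(\kappa+\kappa^{p-1}).\tag{2.5}$$
Indeed, fix a probability density $\varphi\in C_c^\infty(B_4)$. Then $|\frac d{dt}\int u\varphi|\le C\kappa^{p-1}$ and $|u-\int u\varphi|\le8\kappa$.

We use three known facts.

**(F1)** There is $\alpha_0>0$ such that $[\nabla u]_{C^{\alpha_0}(\overline Q_3)}\le C$ for all $u\in\mathcal S$.

**(F2)** If $u$ is $p$-caloric near $\overline Q_1$, there are smooth solutions $u^\varepsilon$ of (2.1) near $\overline Q_1$ such that $u^\varepsilon\to u$ and $\nabla u^\varepsilon\to\nabla u$ uniformly on $\overline Q_1$, along a sequence $\varepsilon\to0$.

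**(F3)** For uniformly parabolic linear equations in divergence form, nonnegative subsolutions satisfy the local $L^2$–$L^\infty$ estimate. Solutions satisfy an interior Hölder estimate in terms of their oscillation.

Fact (F3) is the De Giorgi–Nash–Moser theory [LSU, Chapter III]. Facts (F1) and (F2) follow, for all $p>1$, from the $\varepsilon$-uniform gradient estimates and the approximation procedure of Imbert, Jin and Silvestre [IJS, Sections 2, 4, 5], with their $\gamma$ equal to $p-2$. Here we also use (2.5) and the equivalence of weak and viscosity solutions [JLM].

All estimates below are independent of $\varepsilon$.

## 3. From long to short time increments

In this section $1<p<\infty$. Put $b=\min(p,2)$, $b'=b/(b-1)\ge2$, and
$$\mathcal D(q,q')=(A(q')-A(q))\cdot(q'-q).$$
The function $\phi(s)=(\langle q\rangle+s)^{p-2}s$ is increasing. Integrating $DA$ along a segment gives the standard bounds
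$$|A(q')-A(q)|\le C\phi(s),\qquad \mathcal D(q,q')\ge c\,\phi(s)s,\qquad\text{where } s=|q'-q|.$$
By monotonicity, $\phi(s)s'\le\phi(s)s+\phi(s')s'$. Also $\phi(s)\le Cs^{b-1}$ if $\langle q\rangle\le1$ and $s\le2$. So when $\langle q\rangle,\langle q'\rangle,\langle q''\rangle\le1$,
$$|A(q')-A(q)|\,|q''-q|\le C\big(\mathcal D(q,q')+\mathcal D(q,q'')\big),\tag{3.1}$$
$$|A(q')-A(q)|^{b'}\le C\,\mathcal D(q,q').\tag{3.2}$$

We say that $u$ satisfies $P(M,h,r)$ if
$$u(x,t)-u(x,s)\le M(t-s)\quad\text{whenever }(x,s),(x,t)\in\overline Q_r\text{ and }t-s\ge h.$$

**Lemma 1.** *Let $\sigma=(b-1)/8$. There are $h_0,C>0$ such that, if $u\in\mathcal S$, $|u_t|\le1$, $1\le r\le4$ and $0<h\le h_0$, then*
$$P(M,h,r)\ \Longrightarrow\ P(M+Ch^\sigma,\ h/2,\ r-Ch^\sigma).$$

*Proof.* The hypothesis forces $M\ge-1$, and the conclusion is trivial if $M\ge1$. So assume $|M|\le1$. On $\overline Q_r$ define
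$$v=u-Mt,\qquad m(x,t)=\min_{-r\le s\le t}v(x,s),\qquad w(x,t)=\max_{t\le s\le0}v(x,s).$$

**Step 1: properties of the envelopes.** The functions $m\le v\le w$ are Lipschitz with a universal constant, and $\langle\nabla m\rangle,\langle\nabla w\rangle\le1$ a.e. Both $m$ and $w$ are nonincreasing in $t$, and
$$m_t=0\ \text{ on }\{m<v\},\qquad w_t=0\ \text{ on }\{w>v\}.\tag{3.3}$$
The hypothesis says that $v(x,t)\le v(x,s)$ when $t-s\ge h$. Since $|v_t|\le2$, it follows that
$$0\le w-m\le2h,\qquad w(x,t+h)\le m(x,t)\ \text{ if }t+h\le0.\tag{3.4}$$

We claim that, weakly in $B_r\times(-r+h,0)$,
$$w_t+M\le\operatorname{div}A(\nabla w),\qquad m_t+M\ge\operatorname{div}A(\nabla m).\tag{3.5}$$
Since $v$ is smooth, $w(\cdot,t)$ is semiconvex, uniformly in $t$. Thus at almost every $(x,t)$, the function $w$ is differentiable and has a second-order expansion in $x$. At such a point choose a maximizing time $s$, taking $s=t$ if $w(x,t)=v(x,t)$. Then $v(\cdot,s)$ touches $w(\cdot,t)$ from below at $x$, so
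$$\operatorname{tr}\big(DA(\nabla w)D^2w\big)(x,t)\ge v_t(x,s)+M.$$
If $w=v$ at $(x,t)$, then $w_t=v_t$ there. Otherwise $s>t$, and $v_t(x,s)\ge0=w_t(x,t)$. In both cases the right side is at least $w_t(x,t)+M$.

Now mollify $w$ in $x$. The gradients converge boundedly a.e. The Hessians are bounded below and converge a.e. to $D^2w$. Fatou's lemma gives the first inequality in (3.5).

The argument for $m$ is symmetric, once we note that the initial time causes no difficulty. If $m<v$ at $(x,t)$, every minimizing time $s$ lies in $(t-h,t)\subset(-r,t)$. Hence $v_t(x,s)=0=m_t(x,t)$.

Since $v_t+M=\operatorname{div}A(\nabla v)$, for both $f=v$ and $f=w$ we obtain
$$(f-m)_t\le\operatorname{div}\big(A(\nabla f)-A(\nabla m)\big).\tag{3.6}$$
All time derivatives and fluxes here are bounded. We may therefore test (3.6), on almost every time slice, with nonnegative Lipschitz functions of compact spatial support.

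**Step 2: energy estimates.** Put $\delta=h^\sigma\ge h$. Fix $k\ge0$ and $0<R\le r-2\delta$, and set
$$g=(v-m-k)_+,\qquad G=(w-m-k)_+,\qquad \Gamma=h^b\delta^{-2}\,|\{G>0\}\cap Q_{R+\delta}|.$$
Then $0\le g\le G\le2h$. Define also
$$e_g=\mathbf 1_{\{g>0\}}\mathcal D(\nabla m,\nabla v),\qquad e_G=\mathbf 1_{\{G>0\}}\mathcal D(\nabla m,\nabla w).$$
Let $0\le\zeta\le1$ be a smooth cutoff on $Q_{R+\delta}$ that equals $1$ on $Q_R$ and vanishes near the parabolic boundary, with $|\nabla\zeta|+|\zeta_t|\le C/\delta$.

Test (3.6) with $g\zeta^2$ for $f=v$, and with $G\zeta^2$ for $f=w$. By (3.2), Young's inequality and $\zeta^{b'}\le\zeta^2$,
$$2\zeta\,|A(\nabla w)-A(\nabla m)|\,G|\nabla\zeta|\le\tfrac12e_G\zeta^2+C(G|\nabla\zeta|)^b,$$
and likewise for $g$. Hence
$$\int G^2\zeta^2\,dx\Big|_{t=0}+\iint(e_g+e_G)\zeta^2\le C\iint\big(G^2|\zeta_t|+G^b|\nabla\zeta|^b\big)\le C\Gamma.\tag{3.7}$$

Next test (3.6) for $f=v$ with $\min(g/\eta,1)\,G\zeta^2$. The term in which the gradient falls on the first factor is nonnegative. Drop it and let $\eta\downarrow0$. By (3.1), (3.2) and (3.7),
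$$\iint g_t\,G\zeta^2\le\iint_{\{g>0\}}|A(\nabla v)-A(\nabla m)|\,|\nabla(G\zeta^2)|\le C\Gamma.\tag{3.8}$$

By (3.3), we have $m_t=0$ where $g>0$, and $g=G$ where $w_t\ne0$. Therefore
$$-gG_t=g|w_t|=G|w_t|\quad\text{a.e.}$$
Integrate (3.8) by parts in time. The boundary term at $t=0$ is nonnegative, and the term containing $\zeta_t$ is at most $C\Gamma$. We obtain
$$\iint G|w_t|\,\zeta^2\le C\Gamma.\tag{3.9}$$

**Step 3: gaining a factor $h$.** Fix $(x,t)\in Q_R$ and put $t^*=\min(t+h,0)$. For $t\le s\le t^*$ let
$$y(s)=\big(w(x,s)-m(x,t)-k\big)_+.$$
Then $y(t)=G(x,t)$. Since $m$ is nonincreasing, $y(s)\le G(x,s)$. If $t+h\le0$, then $y(t^*)=0$ by (3.4). Integrating $(y^2)'$ gives
$$G(x,t)^2\le2\int_t^{t^*}(G|w_t|)(x,s)\,ds+\mathbf 1_{\{t>-h\}}G(x,0)^2.$$
Integrate over $Q_R$ and use (3.7) and (3.9). This yields $\iint_{Q_R}G^2\le Ch\Gamma$. Since $h^{b-1}\delta^{-4}=\delta^4$, Chebyshev's inequality gives
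$$|\{w-m>k+\delta h\}\cap Q_R|\le C\delta^4\,|\{w-m>k\}\cap Q_{R+\delta}|.\tag{3.10}$$

**Step 4: conclusion.** Fix an integer $N$ with $4N\sigma>2(n+1)$. Take $h_0$ small enough that $(N+2)\delta<1$. Let
$$E_j=\{w-m>j\delta h\}\cap Q_{r-(j+1)\delta}.$$
Applying (3.10) $N$ times gives $|E_N|\le C^{N+1}h^{4N\sigma}$.

Suppose $w-m>(N+1)\delta h$ at some point of $\overline Q_{r-(N+2)\delta}$. The Lipschitz bound then gives
$$|E_N|\ge c(\delta h)^{n+1}\ge ch^{2(n+1)},$$
which is impossible if $h_0$ is small. So in that cylinder, whenever $t-s\ge h/2$,
$$v(x,t)-v(x,s)\le(w-m)(x,s)\le(N+1)\delta h\le2(N+1)\delta\,(t-s).\qquad\square$$

**Proposition 2.** *There are $h_1\in(0,1)$ and $C_1$ with the following property. If $u\in\mathcal S$, $|u_t|\le1$, and $P(M,h,2)$ holds for some $h\le h_1$, then $u_t\le M+C_1h^\sigma$ in $Q_1$.*

*Proof.* Apply Lemma 1 successively with $h,h/2,h/4,\dots$. The total loss, both in the slope and in the radius, is at most $C\sum_j(2^{-j}h)^\sigma=C_1h^\sigma$. This is at most $1$ if $h_1$ is small. Hence all time difference quotients in $Q_1$ are at most $M+C_1h^\sigma$. $\square$

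**Corollary 3.** *For every $\theta\in(0,1)$ there is $\nu=\nu(n,p,\theta)>0$ with the following property. If $u\in\mathcal S$, $|u_t|\le1$, $|k|\le1$ and $|\{u_t>k\}\cap Q_3|\le\nu$, then $u_t\le k+\theta$ in $Q_1$.*

*Proof.* Choose $h\le h_1$ with $C_1h^\sigma\le\theta/2$. Put $r=\theta h/8$ and $\nu=r|B_r|$. Let $(x,s),(x,t)\in\overline Q_2$ with $t-s\ge h$. Averaging over $B_r(x)$ and using $|\nabla u|\le1$, we get
$$u(x,t)-u(x,s)\le2r+k(t-s)+\frac{2\nu}{|B_r|}\le\Big(k+\frac\theta2\Big)(t-s).$$
Now apply Proposition 2. $\square$

## 4. Proof of Theorem A

**Proposition 4.** *Let $1<p<\infty$. Every $u\in\mathcal S$ satisfies $|u_t|\le C$ in $Q_3$.*

*Proof.* Fix $h\le h_1$ with $C_1h^\sigma\le1/8$. By (2.5), we can fix $\mu\ge1$ so that every member of $\mathcal S$ with $\varrho\le1/\mu$ has oscillation at most $h/8$.

Let $d(x,t)=\min(4-|x|,4+t)$. Let $K=\max_{\overline Q_4}d\,|u_t|$ be attained at $X_0$; we may assume $K>0$. Put $d_0=d(X_0)$ and $L=2|u_t(X_0)|=2K/d_0$. On $X_0+\overline Q_{d_0/2}$ we have $d\ge d_0/2$, and hence $|u_t|\le L$.

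Rescale about $X_0$ by (2.4), with this $\mu$ and with
$$r=\frac{\mu^{p-1}}L=\frac{\mu^{p-1}d_0}{2K}.$$
Suppose $K$ exceeds a sufficiently large constant depending on $n$ and $p$. Since $d_0\le4$, both $4r$ and $4\mu^{2-p}r^2$ are then at most $d_0/2$. So
$$\tilde u\in\mathcal S,\qquad\tilde\varrho\le1/\mu,\qquad|\tilde u_t|\le1,\qquad|\tilde u_t(0,0)|=\tfrac12 .$$
By the choice of $\mu$, both $\tilde u$ and $-\tilde u$ satisfy $P(1/8,h,2)$. Proposition 2 gives $|\tilde u_t(0,0)|\le1/4$, a contradiction. Thus $K\le C$, and the claim follows because $d\ge1$ in $Q_3$. $\square$

Now let $u$ be $p$-caloric near $\overline Q_1$ with $|\nabla u|\le1$ in $Q_1$, and take $u^\varepsilon$ from (F2). For small $\varepsilon$ we have $\langle\nabla u^\varepsilon\rangle\le2$ on $\overline Q_1$. Rescaling about any point of $Q_{3/4}$ with $\mu=2$ and $r=1/32$ gives a member of $\mathcal S$. By Proposition 4,
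$$|u^\varepsilon_t|\le C\quad\text{in }Q_{3/4}.\tag{4.1}$$
This holds for every $p>1$. Letting $\varepsilon\to0$ proves Theorem A. $\square$

## 5. Oscillation decay across the critical set

From now on $p>2$. For $u\in\mathcal S$ we then have $\omega I\le a\le(p-1)\omega I$ and $\omega\le1$. Property (G) is not used in this section.

**Lemma 5.** *Every $u\in\mathcal S$ satisfies $\iint_{Q_3}u_t^2/\omega\le C$.*

*Proof.* Identity (2.3) with $H(q)=|q|^2$ gives $\mathcal L|\nabla u|^2\le-2\omega|D^2u|^2$. Multiply by $\zeta^2$, where $\zeta\in C_c^\infty(B_4)$ is a cutoff equal to $1$ on $B_3$, and integrate over $Q_4$:
$$\iint\omega|D^2u|^2\zeta^2\le C+C\iint\omega|D^2u|\,\zeta|\nabla\zeta|.$$
Young's inequality gives $\iint_{Q_3}\omega|D^2u|^2\le C$. Now use (2.2). $\square$

The next lemma propagates positivity for the degenerate operator $\mathcal L$.

**Lemma 6.** *Given $\lambda,\nu>0$, there are $c,s\in(0,1)$, depending only on $n,p,\lambda,\nu$, with the following property. Let $u\in\mathcal S$, and let $Y\ge0$ be a smooth solution of $\mathcal LY=0$ on $\overline Q_4$. Assume that*
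$$|u_t|\ge\lambda\ \text{ on }\{Y<1\},\qquad|\{Y\ge1\}\cap Q_3|\ge\nu.$$
*Then $Y\ge c$ in $Q_s$.*

*Proof.* Constants in this proof may depend on $\lambda$ and $\nu$. Fix $s\le1/3$ with $3s|B_3|\le\nu/2$. Then the set
$$Z=\{Y\ge1\}\cap\big(B_3\times(-3,-3s)\big)$$
has measure at least $\nu/2$.

**Step 1: the set where $Y$ is very small has small measure.** Let $\eta=e^{-\ell}$ with $\ell\ge4$. Define
$$\Psi(y)=\begin{cases}y+\eta-1-\log(y+\eta),&0\le y\le1-\eta,\\0,&y\ge1-\eta.\end{cases}$$
This function is $C^{1,1}$ and nonincreasing, and $\Psi''\ge(\Psi')^2$ a.e. Put $\chi=\Psi(Y)/\ell$. Then $0\le\chi\le1$, $\chi=0$ on $\{Y\ge1\}$, and $\chi\ge1/2$ on $\{Y\le\eta\}$. Moreover,
$$\mathcal L\chi\le-\ell\,a\nabla\chi\cdot\nabla\chi.$$
Testing with $\zeta^2$ as in Lemma 5 gives $\iint_{Q_3}\omega|\nabla\chi|^2\le C/\ell$. Wherever $\nabla\chi\ne0$ we have $|u_t|\ge\lambda$. So Lemma 5 allows us to remove the weight:
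$$I:=\iint_{Q_3}|\nabla\chi|\le\frac1\lambda\Big(\iint_{Q_3}\omega|\nabla\chi|^2\Big)^{1/2}\Big(\iint_{Q_3}\frac{u_t^2}\omega\Big)^{1/2}\le\frac C{\sqrt\ell}.$$

Fix a probability density $\varphi\in C_c^\infty(B_3)$ and put $\bar\chi(t)=\int\chi\varphi\,dx$. Since $\mathcal L\chi\le0$ and $|a|\le C$,
$$\bar\chi(t)\le\bar\chi(t')+CI\qquad\text{for }-3<t'<t\le0.$$
Poincaré's inequality gives $\iint_{Q_3}|\chi-\bar\chi|\le CI$. Since $\chi=0$ on $Z$, there is $t'\in(-3,-3s)$ with $\bar\chi(t')\le CI$. Hence $\bar\chi\le CI$ on $[-3s,0]$. Using Poincaré's inequality again,
$$\big|\{Y\le\eta\}\cap\big(B_3\times(-3s,0]\big)\big|\le2\int_{-3s}^0\!\int_{B_3}\chi\le\frac C{\sqrt\ell}.\tag{5.1}$$

**Step 2: a lower bound away from the critical set.** Let $\Omega=\overline B_2\times[-2s,0]$ and $\theta\in(0,1)$. Suppose $X\in \Omega$ and $\varrho(X)\ge\theta$. By (F1), $\varrho\ge\theta/2$ on $X+Q_r$, for some $r\le s$ that depends only on $n,p,s,\theta$. On this cylinder $\mathcal L$ is uniformly parabolic, and $(\eta-Y)_+$ is a subsolution. By (F3) and (5.1),
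$$(\eta-Y)_+(X)\le C(\theta)\,\eta\,\ell^{-1/4}.$$
So for each $\theta$ we can choose $\eta$, independently of $u$ and $Y$, such that
$$Y\ge\eta/2\quad\text{on }\Omega\cap\{\varrho\ge\theta\}.\tag{5.2}$$

**Step 3: the Li–Yau functional.** Fix a smooth function $\psi\le1$ on $\Omega$, equal to $1$ on $Q_s$ and to $-1$ on the parabolic boundary of $\Omega$. Take $H(q)=\langle q\rangle^{p/2}$. Since $p/2>1$, we have $D^2H(q)\ge c\langle q\rangle^{p/2-2}\,\mathrm{Id}$. By (2.3),
$$\mathcal L\big(H(\nabla u)\big)\le-cT,\qquad T:=\varrho^{3p/2-4}|D^2u|^2.$$
Since $|\nabla a|\le C\varrho^{p-3}|D^2u|$, we also have
$$\mathcal L\psi\le C\big(1+\varrho^{p-3}|D^2u|\big).$$
Where $|u_t|\ge\lambda$, inequality (2.2) gives $|D^2u|\ge c\varrho^{2-p}$. At such points $T>0$, and
$$1\le C\varrho^{p/2}\,T,\qquad\varrho^{p-3}|D^2u|\le C\varrho^{p/2-1}\,T.$$
Both exponents $p/2$ and $p/2-1$ are positive. We can therefore fix $\theta$ so small that
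$$\mathcal L\big(\psi+H(\nabla u)\big)<0\quad\text{on }\Omega\cap\{\varrho<\theta\}\cap\{|u_t|\ge\lambda\}.\tag{5.3}$$

Choose $\eta$ as in (5.2) for this $\theta$, and set
$$F=H(\nabla u)+\psi-\frac4\eta Y.$$
Since $0\le H(\nabla u)\le1$, we have $F\le0$ on the parabolic boundary of $\Omega$. Suppose $F$ has a positive maximum on $\Omega$. At the maximum point $\mathcal LF\ge0$ and $Y<\eta/2$. Then $\varrho<\theta$ by (5.2), and $|u_t|\ge\lambda$ because $Y<1$. So (5.3) gives $\mathcal LF<0$, a contradiction.

Hence $F\le0$ on $\Omega$, and $Y\ge\eta/4$ on $Q_s$. $\square$

**Proposition 7.** *For every $\lambda\in(0,1)$ there are $c,s\in(0,1)$, depending only on $n,p,\lambda$, such that every $u\in\mathcal S$ with $\lambda\le\sup_{Q_4}|u_t|\le1$ satisfies*
$$\operatorname{osc}_{Q_s}u_t\le(1-c)\operatorname{osc}_{Q_4}u_t.$$

*Proof.* Let $M=\sup_{Q_4}u_t$ and $m=\inf_{Q_4}u_t$; we may assume $m<M$. Replacing $u$ by $-u$ if necessary, we may also assume $M\ge|m|$. Then $M\ge\lambda$.

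*Case 1: $m\ge M/4$.* Then $u_t\ge\lambda/4$ everywhere. The functions
$$\frac{2(M-u_t)}{M-m}\qquad\text{and}\qquad\frac{2(u_t-m)}{M-m}$$
are nonnegative solutions of $\mathcal LY=0$ with sum $2$. One of them is at least $1$ on half of $Q_3$. Lemma 6 applied to that one gives the claim.

*Case 2: $m<M/4$.* Then $\frac34M\le M-m\le2M$. Let $\nu$ be given by Corollary 3 for $\theta=\lambda/4$.

If $|\{u_t<\frac34M\}\cap Q_3|\le\nu$, then Corollary 3 applied to $-u$ gives $u_t\ge M/2$ in $Q_1$. Hence $\operatorname{osc}_{Q_1}u_t\le\frac23(M-m)$.

Otherwise, put $Y=4(M-u_t)/M$. Then $|\{Y\ge1\}\cap Q_3|\ge\nu$, and $u_t>\frac34\lambda$ on $\{Y<1\}$. By Lemma 6, $u_t\le M-cM/4\le M-c(M-m)/8$ in $Q_s$. $\square$

## 6. Proof of Theorem B

It remains to treat the scales at which $u_t$ is small compared with the gradient. At those scales $u$ is close to a $p$-harmonic function. This is the only place where (G) is used.

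For $\tau\in(0,1/16]$ and $\kappa\in\{1,\frac12\}$, let $T_\kappa u$ be the rescaling (2.4) about the origin with
$$r=\tau,\qquad\mu=(\kappa\tau)^{1/(p-1)}.$$
This multiplies $u_t$ by $1/\kappa$. The spatial factor $\tau$ and the time factor $\mu^{2-p}\tau^2=\mu\tau/\kappa$ both lie in $[\tau^2,2\tau]$.

**Lemma 8.** *Assume (G). There are $\tau\in(0,1/16]$ and $\lambda,\theta\in(0,1/2]$ with the following property. If $u\in\mathcal S$, $|u_t|\le2\lambda$ and $\varrho(0,0)\le\theta$, then $T_1u$ and $T_{1/2}u$ belong to $\mathcal S$.*

*Proof.* Let $C$ and $\alpha$ be as in (G). Since $\alpha>1/(p-1)$, we can fix $\tau\le1/16$ such that
$$C(4\tau)^\alpha\le\tfrac12(\tau/2)^{1/(p-1)}.$$
It suffices to show that, for small $\lambda$ and $\theta$,
$$\varrho\le(\tau/2)^{1/(p-1)}\quad\text{on }\overline B_{4\tau}\times[-1,0].\tag{6.1}$$

Suppose (6.1) fails for a sequence $u_j$ with $\lambda_j,\theta_j\to0$, normalized by $u_j(0,0)=0$. Then $\varepsilon_j\le\theta_j\to0$. By (F1), a subsequence converges uniformly on $\overline Q_3$, together with its spatial gradients, to a time-independent function $U$. This limit is $p$-harmonic, with $|\nabla U|\le1$, $U(0)=0$ and $\nabla U(0)=0$. By (G), $|\nabla U|\le C(4\tau)^\alpha$ on $\overline B_{4\tau}$. Hence $u_j$ satisfies (6.1) for large $j$ in the subsequence, a contradiction. $\square$

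**Proposition 9.** *Assume (G), and let $\lambda$ be as in Lemma 8. There is $\beta\in(0,1)$ such that every $u\in\mathcal S$ with $|u_t|\le2\lambda$ satisfies*
$$\operatorname{osc}_{Q_r}u_t\le Cr^\beta\qquad\text{for }0<r\le4.$$

*Proof.* Put $u^0=u$. Given $u^j\in\mathcal S$ with $|u^j_t|\le2\lambda$, let $\varrho^j$ be its regularized gradient length, and proceed as follows.

- If $\varrho^j(0,0)>\theta$, stop.
- Otherwise, if $\sup|u^j_t|\le\lambda$, put $u^{j+1}=T_{1/2}u^j$ and call the index $j$ *small*.
- Otherwise, put $u^{j+1}=T_1u^j$ and call $j$ *large*.

In the last two cases, $u^{j+1}\in\mathcal S$ by Lemma 8, and $|u^{j+1}_t|\le2\lambda$.

Let $\mathcal C_j$ be the cylinder in the original variables that corresponds to $Q_4$ for $u^j$. These cylinders are nested, and $\mathcal C_j\supset Q_{4\tau^{2j}}$. Put $O_j=\operatorname{osc}_{\mathcal C_j}u_t$. We claim that there is $\vartheta=\vartheta(n,p)<1$ such that
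$$O_J\le C\vartheta^J\quad\text{whenever }u^J\text{ is defined.}\tag{6.2}$$

Each small index doubles the rescaled time derivative. So if at least half of the indices $j<J$ are small, then $O_J\le4\lambda\,2^{-J/2}$.

Otherwise at least half of them are large. Take $c$ and $s$ from Proposition 7, and fix an integer $k\ge1$ with $4(2\tau)^k\le s$. For each large $j\le J-k$, that proposition gives $O_{j+k}\le(1-c)O_j$. We can select at least $J/(2k)-1$ such indices, any two differing by at least $k$. Since $O_j$ is nonincreasing,
$$O_J\le4\lambda(1-c)^{J/(2k)-1}.$$
This proves (6.2).

Suppose the construction stops at $J$. By (F1), $\varrho^J\ge\theta/2$ on a cylinder $Q_{r_0}$ of universal size. There $u^J_t$ solves a uniformly parabolic equation. By (F3), there is $\beta_0>0$ such that
$$\operatorname{osc}_{Q_r}u^J_t\le Cr^{\beta_0}\operatorname{osc}_{Q_4}u^J_t\qquad\text{for }0<r\le4.$$
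In the original variables this gives, for $j\ge J$,
$$\operatorname{osc}_{Q_{4\tau^{2j}}}u_t\le C\tau^{2\beta_0(j-J)}O_J.$$

Whether or not the construction stops, we conclude that
$$\operatorname{osc}_{Q_{4\tau^{2j}}}u_t\le C\max(\vartheta,\tau^{2\beta_0})^j\qquad\text{for all }j\ge0.$$
The proposition follows. $\square$

Now let $u$ be as in Theorem B, and take $u^\varepsilon$ from (F2). Rescale $u^\varepsilon$ about any $X_0\in Q_{1/2}$, with $\mu=2$ and a sufficiently small $r=r(n,p)$. By (4.1), the result belongs to $\mathcal S$ and its time derivative is bounded by $2\lambda$. Proposition 9 gives
$$\operatorname{osc}_{X_0+Q_R}u^\varepsilon_t\le CR^\beta\qquad\text{for }0<R\le c.$$
Given two nearby points of $Q_{1/2}$, apply this with $X_0$ the later of the two. For distant points use (4.1). We obtain $\|u^\varepsilon_t\|_{C^\beta(Q_{1/2})}\le C$, uniformly in $\varepsilon$.

By the Arzelà–Ascoli theorem, a subsequence of $u^\varepsilon_t$ converges uniformly on $Q_{1/2}$. The limit is the classical time derivative of $u$, and it satisfies the same bound. Together with the Hölder continuity of $\nabla u$, this proves Theorem B. $\square$
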